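\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tV}{\widetilde V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fu}{\mathfrak u}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
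\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mob}{Mob}

\title{Symmetries of Anosov flows on covers and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the group of homeomorphisms of the universal cover of a transitive Anosov flow which commute with the flow and preserve its strong foliations. Suppose that these foliations are not jointly integrable along any continuum. We prove that the group is then a Lie group, and that it is discrete modulo the flow unless the flow is conjugate, up to finite covers and a cohomological time change, to the geodesic flow of a rank one locally symmetric space. Nothing is assumed about pinching, regularity of the splitting, invariant volumes or the fundamental group. The theorem applies to all contact Anosov flows, gives a complete classification for smooth transitive flows in dimension three, and answers Mitsutani's question on hidden symmetries.
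\end{abstract}

\maketitle

\section{Introduction}

A geometric structure on a closed manifold can have many symmetries which appear only on the universal cover, and these tend to single out algebraic examples. Eberlein \cite{eb} showed that a closed negatively curved manifold is locally symmetric as soon as its universal cover has non-discrete isometry group. Farb and Weinberger \cite{fw} then found that curvature is not the cause, and proved a structure theorem for all closed aspherical Riemannian manifolds.

Mitsutani \cite{mit} proposed a dynamical version of Eberlein's theorem. He considered the diffeomorphisms which commute with a lifted geodesic flow and preserve its horospherical foliations. For strictly $\frac14$-pinched metrics he proved that they form a Lie group, discrete modulo the flow unless the curvature is constant. His proof uses the contact form, a $C^1$ splitting and the sphere at infinity. \textit{Our main result (Theorem \ref{main}) shows that none of these is needed: the dichotomy holds for Anosov flows in general, provided only that the strong foliations are not partially jointly integrable.}

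Throughout, $\varphi^t$ is a transitive Anosov flow generated by a $C^1$ vector field $X$ on a closed connected manifold $V$. We write $TV=E^s\oplus\R X\oplus E^u$ for the splitting, $W^s,W^u$ for the strong foliations and $W^{cs},W^{cu}$ for the weak ones. The same letters denote the lifts to the universal cover $\tV$, and $\Gamma=\pi_1(V)$.

\begin{definition}
The \emph{topological foliated centralizer} $\cG$ is the group of homeomorphisms of $\tV$ which commute with $\varphi^t$ and permute the leaves of $W^s$ and the leaves of $W^u$. It carries the compact-open topology. We put $\cG_c=\cG/\{\varphi^t\}$.
\end{definition}

The group $\cG$ contains $\Gamma$, the flow, and the smooth foliated centralizer of \cite{mit}. It need not be a Lie group. For the constant roof suspension of a hyperbolic automorphism of $\mathbb T^2$ it is $\Homeo(\R)^2\times\R$, because $W^s$ and $W^u$ are jointly integrable. The failure of joint integrability is measured as follows. For $a\in W^u_\loc(x)$ and $b\in W^s_\loc(x)$, let $[a,b]=W^s_\loc(a)\cap W^{cu}_\loc(b)$. The \emph{temporal distance} $\Delta_x(a,b)$ is the small number defined by
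$$\varphi^{\Delta_x(a,b)}[a,b]\in W^u_\loc(b).$$

\begin{definition}\label{nondeg}
The flow is \emph{degenerate} if, possibly after reversing time, there are a point $x$, a compact connected set $K\neq\{x\}$ with $x\in K\subseteq W^u_\loc(x)$, and a neighborhood $B$ of $x$ in $W^s_\loc(x)$, such that $\Delta_x=0$ on $K\times B$. Otherwise it is \emph{nondegenerate}.
\end{definition}

Nondegeneracy is implied by the local $su$-non-degeneracy of Gogolev \cite{gog}, imposed in both time directions. That condition excludes single points where we exclude only continua.

We say that the flow is \emph{of rank one type} if its lift to some finite cover is conjugate, by a time-preserving homeomorphism, to the flow of $X_0/(1+\alpha(X_0))$. Here $X_0$ generates the geodesic flow on a finite cover of the unit tangent bundle of a closed negatively curved locally symmetric manifold, and $\alpha$ is a closed $1$-form with $1+\alpha(X_0)>0$. The form $\alpha$ has to be allowed, since it is exact on the universal cover.

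\begin{main}\label{main}
Let $\varphi^t$ be a nondegenerate transitive Anosov flow. Then $\cG$ is a Lie group, and exactly one of the following holds:
\begin{enumerate}
\item[(a)] $\cG_c$ is discrete;
\item[(b)] $\varphi^t$ is of rank one type.
\end{enumerate}
If the flow is $C^\infty$ and $\cG$ contains a one-parameter group of $C^\infty$ diffeomorphisms not contained in the flow, then (b) holds with a $C^\infty$ conjugacy.
\end{main}

In the next two cases no hypothesis on $\Delta$ is needed.

\begin{corollary}\label{contact}
The conclusions of Theorem \ref{main} hold for every $C^\infty$ contact Anosov flow.
\end{corollary}

\begin{corollary}\label{three}
Let $\varphi^t$ be a $C^\infty$ transitive Anosov flow on a closed $3$-manifold. Then exactly one of the following holds: $\cG_c$ is discrete; the flow is of rank one type; the flow is a constant roof suspension and $\cG\cong\Homeo(\R)^2\times\R$.
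\end{corollary}

\subsection{Hidden Symmetries.}
A \emph{hidden symmetry} of a geodesic flow is a homeomorphism of a finite cover of the unit tangent bundle which commutes with the flow and is not lifted from a smaller cover. We count these up to the flow and up to isomorphism of covers. The notion is modeled on the one for isometries in \cite{fwhid}. Mitsutani asked whether his theorem survives without pinching, and whether infinitely many hidden symmetries force a $\frac14$-pinched metric to be hyperbolic. Both answers are positive.

\begin{corollary}\label{hidden}
Let $M$ be a closed negatively curved manifold of dimension at least $3$, and let $V=SM$. If $M$ is not locally symmetric, then $\Gamma$ has finite index in $\cG_c$. If the geodesic flow has infinitely many hidden symmetries, then $M$ is locally symmetric and arithmetic.
\end{corollary}

In this case $\Gamma$ is a hyperbolic group. Its locally compact envelopes, and their relation to the Hilbert--Smith conjecture, were studied by Mj \cite{mj} and by Bader, Furman and Sauer \cite{bfs}, whose work offers another route to the corollary. That route is not available for Theorem \ref{main}. A general Anosov flow has no ideal boundary, its leaf spaces need not be Hausdorff, and we do not assume that $\Gamma$ is a lattice in $\cG_c$.

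\subsection{Rigidity Without Geometric Structures.}
When $E^s$ and $E^u$ are merely continuous, the Kanai connection used in \cite{mit} does not exist, and Gromov's theory of rigid structures does not apply. We use the temporal distance instead. Its use as a source of coordinates is in the spirit of Otal's cross ratio \cite{otal} and of the matching functions of Gogolev and Rodriguez Hertz \cite{grh}.

\begin{main}\label{lie}
If $\varphi^t$ is nondegenerate, then $\cG$ is locally compact, and hence a Lie group.
\end{main}

The core of the paper is the following classification, which holds for \emph{every} transitive Anosov flow.

\begin{main}\label{class}
Let $L$ be a Lie group acting continuously and faithfully on $\tV$ by elements of $\cG$. Suppose that $L$ contains $\Gamma$, that the flow is a one-parameter subgroup of $L$, and that $\dim L\geq2$. Then one of the following holds.
\begin{enumerate}
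\item[(a)] The flow is of rank one type, and the Lie algebra of $L$ is $\fs\oplus\R$ with $\fs$ simple of real rank one. If the action is $C^\infty$, so is the conjugacy.
\item[(b)] $L$ has a connected abelian normal subgroup $A$ with the following property, possibly after reversing time. Through every $x$ passes a nontrivial arc $K\subseteq Ax\cap W^u_\loc(x)$ such that $\Delta_x=0$ on $K\times B$ for a neighborhood $B$ of $x$ in $W^s_\loc(x)$.
\end{enumerate}
\end{main}

The closest earlier result is the classification of contact Anosov flows with smooth splitting by Benoist, Foulon and Labourie \cite{bfl}, and by Ghys \cite{ghys} in dimension three. We apply it at the last step, and the idea of recognizing leaf stabilizers as parabolic subgroups also comes from \cite{bfl}. Here the transitivity of the group, the smooth structure and the contact form are all conclusions.

\begin{remark}
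Theorem \ref{lie}, and through it Theorem \ref{main}, uses the recent solution of the Hilbert--Smith conjecture in the preprint \cite{hs}. Theorem \ref{class} does not use it, and Corollary \ref{three} needs only the earlier cases of dimension at most three. We do not classify degenerate flows in higher dimensions. We also leave open the question, raised in \cite{mit}, of whether every symmetry of a negatively curved geodesic flow comes from an isometry.
\end{remark}

\subsection{Outline of the Proof.}
In Section \ref{sec:compact} we use $\Delta$ to show that symmetries near the identity are equicontinuous on a ball, and that convergence spreads from a ball to all of $\tV$. In Section \ref{sec:class} we show that the flow acts hyperbolically on suitable subalgebras of the Lie algebra of $L$, modulo isotropy. In the presence of a radical, an element of size $R$ moves points by $O(\log R)$ up to a time shift polynomial in $R$, and comparing these rates forces joint integrability. For a simple ideal, we find a backward orbit which follows a given forward orbit. This leaves no room for directions transverse to the group orbits, so $\tV$ is homogeneous. Section \ref{sec:end} deduces Theorem \ref{main} and the corollaries.

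\section{Preliminaries}

\subsection{Transformation Groups}
For a connected manifold $N$, the group $\Homeo(N)$ is Polish in the compact-open topology \cite{arens}. In particular, a sequence $g_n$ converges whenever $g_m^{-1}g_n$ and $g_mg_n^{-1}$ tend to the identity as $m,n\to\infty$.

\begin{theorem}[\cite{hs}; \cite{mz,pardon} in dimension at most $3$]\label{HS}
A locally compact second countable group acting continuously and faithfully on a connected manifold is a Lie group.
\end{theorem}

By Newman's theorem \cite{newman}, a periodic homeomorphism of a connected manifold which fixes a nonempty open set pointwise is the identity. Nontrivial compact Lie groups have torsion, so we obtain:

\begin{corollary}\label{newman}
A compact group of homeomorphisms of a connected manifold which fixes a nonempty open set pointwise is trivial.
\end{corollary}

\subsection{Anosov Flows}
We use an adapted metric on $V$ and write $d$ for the distance in $\tV$. The distances along strong leaves are $d^s,d^u$, and $W^\bullet_r(x)$ is a ball in a leaf. We fix $\eps>0$ much smaller than the scale of local product structure. The letters $C,c$ denote positive constants which may change from line to line. Every statement below has a counterpart with time reversed.

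A leaf meets a foliation chart in countably many plaques. So a connected subset of a leaf which lies in a chart lies in one plaque. We use this constantly. It shows that a continuous path in a leaf is continuous in the leaf metric, that a path in the intersection of a weak stable and a strong unstable leaf is constant, and that elements of $\cG$ send small plaques into plaques. It also shows that $\cG$ is closed in $\Homeo(\tV)$.

By transitivity, periodic orbits are dense in $V$, and so is every weak leaf \cite{plante}. The same is true on finite covers. Flowing forward gives
\begin{equation}\label{log}
d(x,y)\leq C\log(2+d^s(x,y)),\qquad y\in W^s(x).
\end{equation}
We write $\pr_x$ for the projection of a neighborhood of $x$ to $W^u_\loc(x)$ along weak stable plaques.

\begin{theorem}[\cite{bfl,ghys}]\label{BFL}
A $C^\infty$ contact Anosov flow on a closed manifold whose bundles $E^s,E^u$ are $C^\infty$ is of rank one type, with a $C^\infty$ conjugacy.
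\end{theorem}

\subsection{Temporal Distance}
The function $\Delta_x(a,b)$ is uniformly continuous in $(x,a,b)$, and vanishes if $a=x$ or $b=x$.

\begin{lemma}\label{invariance}
Let $g\in\cG$. Let $A\subseteq W^u_\eps(x)$ and $B\subseteq W^s_\eps(x)$ be path-connected sets containing $x$, with $gA\subseteq W^u_\eps(gx)$ and $gB\subseteq W^s_\eps(gx)$. Then for $a\in A$ and $b\in B$,
$$g[a,b]=[ga,gb],\qquad \Delta_{gx}(ga,gb)=\Delta_x(a,b).$$
\end{lemma}

\begin{proof}
Choose paths $a_\sigma$ in $A$ and $b_\tau$ in $B$ from $x$ to $a$ and $b$. The two maps $g[a_\sigma,b_\tau]$ and $[ga_\sigma,gb_\tau]$ of the square agree on two adjacent sides. Both send horizontal segments into weak unstable leaves and vertical segments into strong stable leaves. Subdivide the square finely. By local product structure, agreement at three vertices of a small square implies agreement at the fourth. This gives the first identity.

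Each of the continuous functions $\Delta_x(a_\sigma,b)$ and $\Delta_{gx}(ga_\sigma,gb)$ is a time which carries $g[a_\sigma,b]$ into $W^u(gb)$. So the set of $\sigma$ where they agree is open and closed, and it contains $0$.
\end{proof}

Let $B$ be a compact neighborhood of $x$ in $W^s_\eps(x)$, and define
\begin{equation}\label{theta}
\Theta\colon W^u_\eps(x)\to C^0(B),\qquad \Theta(a)=\Delta_x(a,\cdot).
\end{equation}
For $a$ near $a_0$ and $b$ near $x$ we have $\Delta_{a_0}(a,[a_0,b])=\Delta_x(a,b)-\Delta_x(a_0,b)$. So for a nondegenerate flow, $\Theta$ is constant on no nontrivial continuum. Taking Hausdorff limits, we get:
\begin{itemize}
\item[(N)] inside a fixed compact subset of $W^u_\eps(x)$, connected sets on which $\Theta$ has small oscillation have small diameter.
\end{itemize}

\section{Theorem \ref{lie}: Local Compactness}\label{sec:compact}

In this section the flow is nondegenerate. We first show that a bound for $g^{-1}$ along $W^s$ gives a modulus of continuity for $g$ along $W^u$.

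\begin{lemma}\label{equi}
Given $r,\eta\in(0,\eps)$ there is $\delta>0$ with the following property. If $g\in\cG$ and $g^{-1}W^s_r(gx)\subseteq W^s_\eps(x)$, then $gW^u_\delta(x)\subseteq W^u_\eta(gx)$.
\end{lemma}

\begin{proof}
There is $\kappa>0$ such that, for every $y$ and every path $K$ in $\overline{W^u_\eta(y)}$ from $y$ to the boundary, $|\Delta_y|>\kappa$ somewhere on $K\times W^s_r(y)$. Otherwise, since $V$ is compact, a Hausdorff limit of such paths would contradict nondegeneracy. Choose $\delta$ so that $|\Delta_x|<\kappa$ on $W^u_\delta(x)\times W^s_\eps(x)$ for all $x$.

Suppose that the image of a path from $x$ in $W^u_\delta(x)$ leaves $W^u_\eta(gx)$. Stop the path at the first exit time. Lemma \ref{invariance}, with $B=g^{-1}W^s_r(gx)$, gives a contradiction.
\end{proof}

The next step plays the role of the connectedness argument of van Dantzig and van der Waerden for isometry groups.

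\begin{proposition}\label{spread}
If $g_n\in\cG$ tends to the identity uniformly on a nonempty open set, then it tends to the identity in $\cG$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of points near which $g_n$ tends uniformly to the identity. It is open and flow-invariant. By Brouwer's theorem, $g_n^{-1}$ also tends to the identity locally uniformly on $\Omega$. We show that $A=W^u_{\eps/2}(x)$ lies in $\Omega$ for each $x\in\Omega$. Together with the time-reversed statement, this gives $\Omega=\tV$.

Define $\Theta$ by \eqref{theta}, where $B\subseteq\Omega$ is a small closed stable ball about $x$. Let $A_0$ be the component of $x$ in $A\cap\Omega$, and suppose that it has a boundary point $a_*\in A$. Let $N$ be the component of $a_*$ in
$$\{a\in A:\|\Theta(a)-\Theta(a_*)\|<\kappa\}.$$
By (N), $N$ is relatively compact in $A$ if $\kappa$ is small. Then $\|\Theta-\Theta(a_*)\|=\kappa$ on $\partial N$.

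Fix a path in $A_0$ from $x$ to a point $a_1\in N\cap A_0$. Put $f_n=\pr_x\circ g_n$ where this is defined. Continue the path from $a_1$ by any path in $N$. As long as $f_n$ maps the continuation into $\overline N$, Lemma \ref{invariance} applies along it and gives
$$\Delta_x(a,b)=\Delta_{g_nx}(g_na,g_nb),\qquad b\in B.$$
Since $g_n\to\mathrm{id}$ on $B$, it follows that $\|\Theta(f_na)-\Theta(a)\|\leq\delta_n$, where $\delta_n\to0$ does not depend on the continuation. If the continuation stays in a fixed compact subset of $N$ and $n$ is large, its image therefore cannot approach $\partial N$.

Thus $f_n$ is eventually defined on each compact subset of $N$, maps it into a fixed compact subset of $N$, and satisfies $\Theta\circ f_n\to\Theta$ there. By (N) the sequence is equicontinuous on compact sets. The same holds for $g_n^{-1}$, which induces the inverse map on weak stable plaques. So every subsequence of $f_n$ has a limit point in
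$$P=\{f\in\Homeo(N):\Theta\circ f=\Theta,\ f=\mathrm{id}\text{ on }N\cap A_0\}.$$

The group $P$ is equicontinuous by (N), and it preserves the compact sets $\{a\in N:\|\Theta(a)-\Theta(a_*)\|\leq\kappa'\}$ for $\kappa'<\kappa$. Hence it is compact, and so trivial by Corollary \ref{newman}. Thus $g_n\to\mathrm{id}$ locally uniformly on $N$. The identity $g_n[a,b]=[g_na,g_nb]$ now shows that $N\subseteq\Omega$. So $a_*\in A_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lie}]
Fix $x_0\in\tV$. Let $U$ be the set of $g\in\cG$ such that $g$ and $g^{-1}$ move each point of the closed ball $\overline B(x_0,3\eps)$ by less than $\eps/100$. For $g\in U$ and $x\in B(x_0,\eps)$, the hypothesis of Lemma \ref{equi} holds with $r=\eps/4$, as does its time reversal. By local product structure, $U$ is equicontinuous on $B(x_0,\eps)$.

Given a sequence in $U$, pass to a subsequence $g_n$ such that $g_n$ and $g_n^{-1}$ converge uniformly on $B(x_0,\eps/2)$. As $m,n\to\infty$, the maps $g_m^{-1}g_n$ and $g_mg_n^{-1}$ tend to the identity near $x_0$. By Proposition \ref{spread} they do so in $\cG$, so $g_n$ converges. Hence $U$ is a relatively compact neighborhood of the identity, and Theorem \ref{HS} applies.
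\end{proof}

\section{Lie Groups of Symmetries: Proof of Theorem \ref{class}}\label{sec:class}

Let $\fl$ be the Lie algebra of $L$. We regard $X$ as a central element of $\fl$. Let $\fh\subseteq\fl$ be a subalgebra which contains $X$ and is invariant under a finite index subgroup of $\Gamma$. Passing to a finite cover, we assume that $\Gamma$ preserves $\fh$, and we put $\rho(\gamma)=\Ad(\gamma)|_\fh$.

Choose Euclidean norms $\|\cdot\|_x$ on $\fh$, continuous in $x\in\tV$, with $\|\rho(\gamma)\xi\|_{\gamma x}=\|\xi\|_x$. Quotients of $\fh$ carry the quotient norms. By compactness of $V$,
\begin{equation}\label{norms}
\|\xi\|_y\leq Ce^{Cd(x,y)}\|\xi\|_x.
\end{equation}
For the same reason, if $\|\xi\|_x$ is small then $\exp\xi$ is close to the identity on the unit ball about $x$, uniformly in $x$.

\subsection{Stabilizers of Leaves}
For $\bullet\in\{s,u,cs,cu\}$, let $\fh^\bullet(x)$ be the set of $\xi\in\fh$ whose one-parameter group preserves $W^\bullet(x)$. Let $\fh^0(x)$ be the isotropy algebra of $x$. These sets are constant along orbits of the flow and equivariant under the normalizer of $\fh$ in $L$.

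\begin{lemma}\label{stab}
Each $\fh^\bullet(x)$ is a subalgebra, has constant dimension, and depends continuously on $x$. Moreover:
\begin{enumerate}
\item[(a)] $\fh^{cs}=\fh^s\oplus\R X$ and $\fh^s\cap\fh^{cu}=\fh^0$;
\item[(b)] if $\fh^{cs}=\fh^{cu}=\fh$, then $\fh=\R X$;
\item[(c)] for every small $r>0$ there is $\kappa>0$ such that $d(\pr_x(\exp(\xi)x),x)\geq\kappa$ whenever $\|\xi\|_x=r$ and $\xi$ is orthogonal at $x$ to $\fh^{cs}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $x_n\to x$, $\xi_n\to0$ and $\exp(\xi_n)x_n\in W^\bullet_\loc(x_n)$. We first note that
\begin{equation}\label{powers}
m_n\xi_n\to\xi,\quad m_n\in\mathbb Z\qquad\Longrightarrow\qquad\xi\in\fh^\bullet(x).
\end{equation}
Indeed, elements near the identity send small plaques into plaques. By induction on $|j|$, the point $\exp(j\xi_n)x_n$ stays in $W^\bullet_\loc(x_n)$ while $j\xi_n$ stays in a fixed small ball. In the limit, $\exp(\tau\xi)x\in W^\bullet_\loc(x)$ for small $\tau$.

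Applying \eqref{powers} to $\xi_n=\log(\exp(\xi/n)\exp(\eta/n))$ shows that $\fh^\bullet(x)$ is a linear subspace. It is invariant under $\Ad(\exp\tau\xi)$ for each of its elements $\xi$, so it is a subalgebra. By \eqref{powers} it is also upper semicontinuous in $x$. The set where $\dim\fh^{cs}$ is maximal is therefore closed. It is also $\Gamma$-invariant and a union of weak stable leaves, so it is all of $\tV$.

For $\xi\in\fh^{cs}(x)$ and small $\tau$ we have $\exp(\tau\xi)x\in\varphi^{\beta(\tau)}W^s_\loc(x)$. The function $\beta$ is continuous and locally additive, hence linear. This gives the first part of (a), and the second holds because a path in $W^s(x)\cap W^{cu}(x)$ is constant. All four dimensions are now constant, and continuity follows.

In (b), each $\xi$ satisfies $\xi-\beta(x)X\in\fh^0(x)=\fh^s(x)\cap\fh^u(x)$ for a unique number $\beta(x)$. This number is constant along both weak foliations, hence constant. By faithfulness $\xi=\beta X$.

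Finally, by \eqref{powers} and compactness of $V$, we have $\pr_x(\exp(\xi)x)\neq x$ for all sufficiently small nonzero $\xi$ orthogonal to $\fh^{cs}(x)$, uniformly in $x$. Compactness then gives (c).
\end{proof}

Leaves in $\tV$ are not known to be closed. The next lemma lets us ignore this.

\begin{lemma}\label{lift}
Let $g_\tau$ be a path in $L$ and $W$ a weak stable leaf. Let $y_\tau,y'_\tau$ be paths in one strong unstable leaf, with $y_\tau,y'_\tau\in g_\tau W$ for all $\tau$. If $y_0=y'_0$, then $y_\tau=y'_\tau$ for all $\tau$.
\end{lemma}

\begin{proof}
The paths $g_\tau^{-1}y_\tau$ and $g_\tau^{-1}y'_\tau$ lie in $W$. Near a time at which they agree, they lie in one small plaque. Then $y_\tau$ and $y'_\tau$ share a weak stable plaque and a strong unstable plaque, so they are equal. The set of times of agreement is thus open and closed.
\end{proof}

\subsection{Hyperbolicity}
From now on $\fh\neq\R X$, and $\fh/\R X$ is abelian or simple. In the simple case $\fh=\fs\oplus\R X$ with $\fs=[\fh,\fh]$. After a further finite cover, $\rho$ takes values in the adjoint group $\Int(\fs)$. We put
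$$\fp(x)=\fs\cap\fh^{cs}(x),\qquad\fq(x)=\fs\cap\fh^{cu}(x).$$
We count $\fs$ itself as a parabolic subalgebra.

\begin{lemma}\label{parabolic}
In the simple case, $\fp(x)$ and $\fq(x)$ are parabolic.
\end{lemma}

\begin{proof}
Let $x_n=\varphi^nx$. We claim that if $\xi_n\to\xi$ in $\fs$ and $\|\xi_n\|_{x_n}$ is bounded, then $\xi\in\fp(x)$. For $\tau$ in a fixed small interval, Lemma \ref{lift} gives
$$\pr_x(\exp(\tau\xi_n)x)=\varphi^{-n}\pr_{x_n}(\exp(\tau\xi_n)x_n).$$
The right side tends to $x$, which proves the claim. It holds equally along subsequences.

Choose $\gamma_n\in\Gamma$ with $\gamma_nx_n$ bounded, and take Cartan decompositions $\rho(\gamma_n)=k'_na_nk_n$. Along a subsequence, $k_n\to k$. There is a fixed minimal parabolic subalgebra $\mathfrak b$ on which the $a_n$ are uniformly bounded. The claim applies to $\xi_n=k_n^{-1}\eta$ for $\eta\in\mathfrak b$. So $\fp(x)\supseteq k^{-1}\mathfrak b$.
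\end{proof}

By continuity, all the $\fp(x)$ lie in a single conjugacy class $\cF$, a compact flag manifold. Since $T_f\cF=\fs/f$, each norm $\|\cdot\|_x$ gives a Riemannian metric on $\cF$. Up to the action of $\rho(\Gamma)$, these metrics lie in a compact family.

\begin{lemma}\label{flag}
Let $g_n\in\Int(\fs)$ and let $O\subseteq\cF$ be open. If the diameter of $g_nO$ tends to $0$, then $Dg_n\to0$ locally uniformly on $O$.
\end{lemma}

\begin{proof}
We may pass to subsequences, shrink $O$ slightly, and discard convergent factors. So we may assume that $g_n=\exp Y_n$, where $Y_n$ lies in a closed Weyl chamber of a Cartan subspace $\fa$, and each simple root either vanishes on all $Y_n$ or tends to infinity. Then there is a parabolic subgroup $Q=UZ$ such that $Z$ centralizes $g_n$ and $g_nug_n^{-1}\to e$ for $u\in U$.

By the Bruhat decomposition, each $Q$-orbit in $\cF$ contains a point $w$ fixed by $\exp\fa$. On this orbit $g_n(uzw)\to zw$, locally in the $C^1$ topology. The limit map preserves each orbit and is constant on $O$. So $O$ lies in one orbit, which must be open, and the lemma follows.
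\end{proof}

\begin{proposition}\label{hyp}
For all $x\in\tV$ and $t\geq0$,
$$\begin{aligned}
\|v\|_{\varphi^tx}&\geq C^{-1}e^{ct}\|v\|_x&&\text{for }v\in\fh/\fh^{cs}(x),\\
\|v\|_{\varphi^{-t}x}&\geq C^{-1}e^{ct}\|v\|_x&&\text{for }v\in\fh/\fh^{cu}(x).
\end{aligned}$$
\end{proposition}

\begin{proof}
It suffices to find $T$ such that $\|v\|_x\leq\frac12\|v\|_y$ for all $x$ and $v\in\fh/\fh^{cs}(x)$, where $y=\varphi^Tx$.

Suppose that $\fh/\R X$ is abelian. Scale $v$ so that $\|v\|_y=2r$, with $r$ small and fixed. Let $\xi$ and $\xi'$ be its shortest representatives at $y$ and at $x$. As brackets lie in $\R X$, we have $\exp(\tau\xi)W^{cs}(x)=\exp(\tau\xi')W^{cs}(x)$. If $\|\xi'\|_x>r$, choose $\tau<1$ with $\|\tau\xi'\|_x=r$. By Lemma \ref{lift},
$$\pr_x(\exp(\tau\xi')x)=\varphi^{-T}\pr_y(\exp(\tau\xi)y).$$
For large $T$ this contradicts Lemma \ref{stab}(c).

In the simple case, $\fp(\pr_y(\exp(\xi)y))=\exp(\xi)\cdot\fp(y)$ for small $\xi\in\fs$. So $\fp(W^u_\eps(y))$ contains a ball of fixed radius about $\fp(y)$, for the metric at $y$. It equals $\fp(\varphi^{-T}W^u_\eps(y))$, whose diameter for the metric at $x$ tends to $0$ uniformly as $T\to\infty$. If no $T$ worked, we would take counterexamples $x_n,y_n$ with $T_n\to\infty$. After translating by $\Gamma$, we may assume that $x_n$ and $\gamma_n^{-1}y_n$ converge for some $\gamma_n\in\Gamma$. The maps $\rho(\gamma_n)$ would then contradict Lemma \ref{flag}.
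\end{proof}

\begin{corollary}\label{split}
We have $\fh=(\fh^s(x)+\fh^u(x))\oplus\R X$ for all $x$. The orbits of the flow are uniform quasi-geodesics in $\tV$:
\begin{equation}\label{qg}
|t|\leq C\,(1+d(x,\varphi^tx)).
\end{equation}
\end{corollary}

\begin{proof}
Both inequalities of Proposition \ref{hyp} pass to the quotient $\fh/(\fh^{cs}+\fh^{cu})$, so this quotient is zero. If $X=\xi^s+\xi^u$ with $\xi^s\in\fh^s$ and $\xi^u\in\fh^u$, then $\xi^s\in\fh^s\cap\fh^{cu}=\fh^0$. This gives $X\in\fh^u$, which is false. By Lemma \ref{stab}(b), one of the two quotients in Proposition \ref{hyp} is nonzero. Comparing its growth with \eqref{norms} gives \eqref{qg}.
\end{proof}

Let $\mu_x\in\fh^*$ be the functional with kernel $\fh^s(x)+\fh^u(x)$ and $\mu_x(X)=1$. It is continuous in $x$, equivariant, and constant along the flow. Note also that the natural map $\fh^u/\fh^0\to\fh/\fh^{cs}$ is an isomorphism, uniformly bounded together with its inverse.

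\subsection{The Abelian Case}

\begin{proposition}\label{abelian}
If $\fh/\R X$ is abelian, then $\mu_x$ does not depend on $x$.
\end{proposition}

\begin{proof}
The subalgebras $\fh^s(y)$ and $\fh^u(y)$ do not contain $X$, so they are abelian. Let $R\geq2$, and let $\zeta_0\in\fh^u(y)$ satisfy $\|\zeta_0\|_y\leq R$. By Proposition \ref{hyp}, there are $T\leq C\log R$ and $\zeta\in\zeta_0+\fh^0(y)$ such that $\|\zeta\|_{\varphi^{-T}y}$ is below any small constant fixed in advance. Writing $\exp\zeta=\varphi^T\exp(\zeta)\varphi^{-T}$ and $y_1=\exp(\zeta)y=\exp(\zeta_0)y$, we get
\begin{equation}\label{renorm}
\|\zeta\|_y\leq R^C,\qquad d^u(y,y_1)\leq R^C,\qquad\exp(\zeta)W^s_{R^{-C}}(y)\subseteq W^s_\eps(y_1).
\end{equation}
Reversing time gives
\begin{equation}\label{move}
d^s(z,\exp(\theta)z)\leq R^C\qquad\text{if }\theta\in\fh^s(z),\ \|\theta\|_z\leq R.
\end{equation}

Fix $\xi\in\fh$ and a compact $C^1$ arc $J$ in a strong stable leaf, with endpoints $x,x'$. Constants may now depend on $\xi$ and $J$. For each $y\in J$ choose a decomposition $\xi=\xi^u+\xi^s+\mu_y(\xi)X$, with $\xi^u\in\fh^u(y)$ and $\xi^s\in\fh^s(y)$ uniformly bounded. Since $[\xi^u,\xi^s]\in\R X$,
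$$\exp(R\xi)=\varphi^{t_R(y)}h_y,\qquad h_y=\exp(R\xi^u)\exp(R\xi^s),$$
where $t_R(y)=R\mu_y(\xi)+R^2q(y)$ and $q(y)$ does not depend on $R$.

\begin{claim}\label{small}
We have $d(y,h_yy)\leq C\log R$, and the set $h_yW^s_{R^{-C}}(y)$ has $d^s$-diameter at most $R^C$.
\end{claim}

\begin{proof}
Take $\zeta$ and $y_1$ as in \eqref{renorm} for $\zeta_0=R\xi^u$. Then $h_y=\exp\zeta\exp\theta$, where $\theta=(R\xi^u-\zeta)+R\xi^s\in\fh^s(y)$. Equivalently,
$$h_y=\exp\theta_1\exp\zeta,\qquad\theta_1=\theta+[\zeta,\theta]\in\fh^s(y_1).$$
By \eqref{log} and \eqref{renorm}, $d(y,y_1)\leq C\log R$. By \eqref{norms}, $\|\theta_1\|_z\leq R^C$ for all $z\in W^s_\eps(y_1)$. Now \eqref{renorm} and \eqref{move} show that $h_yW^s_{R^{-C}}(y)\subseteq W^s_{R^C}(y_1)$. Both assertions follow, the first by \eqref{log}.
\end{proof}

Choose points $x=y^0,\dots,y^N=x'$ on $J$, with $N\leq R^C$, such that each lies in the ball of Claim \ref{small} about the previous one. Put $t_i=t_R(y^i)$ and $w_i=h_{y^i}y^i$, and let $t_j$ be the smallest of the $t_i$. The points
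$$\varphi^{-t_j}\exp(R\xi)y^i=\varphi^{t_i-t_j}w_i$$
lie on one strong stable leaf. Since $t_i-t_j\geq0$, the claim shows that consecutive ones are at stable distance at most $R^C$. So the whole chain has stable diameter at most $R^C$. By \eqref{log}, it lies within $C\log R$ of $w_j$.

By the claim, every $w_i$ is within $C\log R$ of $x$. Hence $d(w_i,\varphi^{t_i-t_j}w_i)\leq C\log R$, and \eqref{qg} gives $t_i-t_j\leq C\log R$. In particular the polynomial $R\mapsto t_R(x)-t_R(x')$ is $O(\log R)$. Its linear coefficient $\mu_x(\xi)-\mu_{x'}(\xi)$ must vanish.

Thus $\mu$ is constant along $W^s$. By symmetry it is constant along $W^u$, and hence on $\tV$.
\end{proof}

\begin{corollary}\label{caseb}
If $\fh/\R X$ is abelian and $\fh$ is $\Ad(L)$-invariant, then Theorem \ref{class}(b) holds with $A=\exp(\ker\mu)$.
\end{corollary}

\begin{proof}
By equivariance, $\ker\mu$ is $\Ad(L)$-invariant. So $[\fh,\ker\mu]\subseteq\ker\mu\cap\R X=0$, and $A$ is abelian and normal. Reversing time if necessary, $\fh^{cs}\neq\fh$. Take $\xi\in\fh^u(x)\setminus\fh^0(x)$.

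For $b\in W^s_{\eps/2}(x)$ we have $\mu_b(\xi)=0$. So $\xi=\xi_b+\theta_b$, with $\xi_b\in\fh^u(b)$ and $\theta_b\in\fh^s(b)$ uniformly bounded. For small $\tau$,
$$\exp(\tau\xi_b)b=\exp(\tau\xi)\exp(-\tau\theta_b)b\in W^u_\loc(b)\cap W^s_\loc(\exp(\tau\xi)x).$$
This says that $\Delta_x(\exp(\tau\xi)x,b)=0$.
\end{proof}

\subsection{The Simple Case: Homogeneity}
Now $\fh=\fs\oplus\R X$. Let $S$ and $H$ be the connected subgroups of $L$ with Lie algebras $\fs$ and $\fh$, with their own Lie group topologies. By Lemma \ref{stab}(b) we may assume that $\fp\neq\fs$, so that $\dim\cF>0$.

Fix $x\in\tV$ and write $x_t=\varphi^tx$. Let $P\subseteq S$ be the connected subgroup with Lie algebra $\fp(x)$. It preserves $W^{cs}(y)$ whenever $\fp(y)=\fp(x)$. We first move the forward orbit of $x$ a bounded distance, into a leaf with any prescribed stabilizer.

\begin{lemma}\label{follow}
For each $f\in\cF$ there is a path $(k_t)_{t\geq0}$ in $S$ such that:
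\begin{enumerate}
\item[(a)] $k_t\cdot\fp(x)=f$ and $k_t\in k_0P$;
\item[(b)] the maps $k_t^{\pm1}$ are equicontinuous on the ball of any fixed radius about $x_t$, uniformly in $t$;
\item[(c)] $z_t=k_tx_t$ is a uniformly continuous path in the leaf $k_0W^{cs}(x)$, and $d(z_t,x_t)$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Any two points of $\cF$ lie in a common translate of the open Bruhat cell. So $f=\exp(\eta)\cdot\fp(x)$ for a nilpotent $\eta\in\fs$. Let $\sigma(\tau)=\exp(\tau\eta)\cdot\fp(x)$ for $0\leq\tau\leq1$. In Pl\"ucker coordinates, all translates of $\sigma$ under $\Int(\fs)$ are polynomial curves of bounded degree. By Crofton's formula their lengths are bounded. Hence the length of $\sigma$ for the metric at $x_t$ is bounded independently of $t$.

Let $\xi_t(\tau)\in\fs$ be the shortest representative of $\sigma'(\tau)$ for $\|\cdot\|_{x_t}$. Solve $k'(\tau)k(\tau)^{-1}=\xi_t(\tau)$ with $k(0)=e$, and set $k_t=k(1)$. Then $k(\tau)\cdot\fp(x)=\sigma(\tau)$. So $\exp(-\tau\eta)k(\tau)$ is a path from $e$ in the normalizer of $\fp(x)$, and it lies in $P$. This proves (a).

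The integral $\int_0^1\|\xi_t(\tau)\|_{x_t}\,d\tau$ is bounded. Also $\int_0^1\|\xi_t-\xi_{t'}\|_{x_t}\,d\tau\to0$ uniformly as $|t-t'|\to0$, since the two norms become uniformly close. Choose $\gamma_t\in\Gamma$ with $\gamma_tx_t$ in a fixed compact set. Then the paths $s\mapsto\gamma_tk_{t+s}\gamma_t^{-1}$, $0\leq s\leq1$, are equicontinuous and stay in a fixed compact subset of $S$. This gives (b) and (c).
\end{proof}

\begin{lemma}\label{morse}
In the metric of its weak stable leaf, the path $z_t$ stays a bounded distance from a forward half-orbit or from a backward half-orbit.
\end{lemma}

\begin{proof}
By \eqref{qg} there are no periodic orbits in $\tV$. So the leaf is the product of a strong stable leaf with $\R$. Given two of its points, follow their forward orbits up to the first strong stable leaf which both have reached and on which they are at distance at most $1$. Join them there. The result is a path which goes forward along one orbit and then backward along another.

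For points at bounded distance, this path has bounded diameter. Triangles of such paths are uniformly thin, because orbits which have come close stay close. By the criterion of Masur--Schleimer and Bowditch \cite[Proposition 3.1]{bow}, these two properties imply that the leaf is Gromov hyperbolic and that these paths are uniformly Hausdorff close to geodesics.

By Lemma \ref{follow}(c) and \eqref{qg}, $z_t$ is a quasi-geodesic in the leaf. By the Morse lemma, $z|_{[0,T]}$ is uniformly close to the above path from $z_0$ to $z_T$. Let $T\to\infty$. If the forward parts have unbounded length, $z_t$ follows the forward orbit of $z_0$. Otherwise the backward parts subconverge to a backward half-orbit, which $z_t$ follows.
\end{proof}

Call $f$ \emph{forward} or \emph{backward} accordingly. In either case $z_t$ advances along the half-orbit at a linear rate, and $\fp=f$ on that half-orbit. By Proposition \ref{hyp} and \eqref{norms}:
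\begin{itemize}
\item[(D)] for every nonzero $v\in T_f\cF$, the norm $\|v\|_{x_t}$ grows exponentially if $f$ is forward, and decays exponentially if $f$ is backward.
\end{itemize}
The volume of $\cF$ for the metric at $x_t$ is bounded in $t$. By (D) and Fatou's lemma, \emph{some $f$ is backward}.

It follows that $\fq\neq\fs$. Otherwise $\fs=[\fh^{cu},\fh^{cu}]\subseteq\fh^u(x)$. The path $k_tx$ would lie in $W^u(x)\cap k_0W^{cs}(x)$ and would be constant. Then $z_t=\varphi^tz_0$, and every $f$ would be forward. So everything above also applies with time reversed.

\begin{proposition}\label{transitive}
The group $H$ acts transitively on $\tV$.
\end{proposition}

\begin{proof}
We claim that if $\hat x\in W^u_\loc(x)$ is close to $x$ and $\fp(\hat x)=\fp(x)$, then $\hat x=x$. Let $\widehat W=W^{cs}(\hat x)$. This leaf is preserved by $P$, so $k_t\widehat W=k_0\widehat W$ for all $t$.

Take a backward $f$, so that $z_t$ follows the backward orbit of some point $z$. Replacing $z$ by a point far along its forward orbit, we can write
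$$z_t=\varphi^{-\tau(t)}b_t,\qquad\tau(t)\geq0,\quad b_t\in W^s_\eps(z),$$
with $\tau$ and $b$ continuous. The point $\hat b=\varphi^{\tau(0)}k_0\hat x$ is close to $b_0$. Put
$$\hat z_t=\varphi^{-\tau(t)}\big(W^u_\loc(b_t)\cap W^{cs}_\loc(\hat b)\big).$$
This is a path in $k_0\widehat W$. As the backward flow contracts $W^u$, we have $\sup_td(\hat z_t,z_t)\to0$ when $\hat x\to x$.

By Lemma \ref{follow}(b), $\hat x_t=k_t^{-1}\hat z_t$ stays close to $x_t$ for all $t\geq0$. It is a path in $\widehat W$ which starts in the plaque of $\hat x$. So the path $\varphi^{-t}\pr_{x_t}(\hat x_t)$ lies in $W^u(x)\cap\widehat W$ and is constantly equal to $\hat x$. It also tends to $x$. This proves the claim.

Choose a continuous section $f\mapsto s_f\in S$ near $\fp(x)$, with $s_f\cdot\fp(x)=f$ and $s_{\fp(x)}=e$. For $y\in W^u_\loc(x)$ near $x$, apply the claim to $\pr_x(s_{\fp(y)}^{-1}y)$. It gives $y=\pr_x(s_{\fp(y)}x)$. Hence $\fp|_{W^u_\loc(x)}$ and $f\mapsto\pr_x(s_fx)$ are mutually inverse near $x$ and $\fp(x)$.

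Thus $\dim\fh/\fh^{cs}=\dim E^u$, and likewise $\dim\fh/\fh^{cu}=\dim E^s$. By Corollary \ref{split}, $\dim\fh/\fh^0=\dim V$ at every point. By invariance of domain all $H$-orbits are open, so there is only one.
\end{proof}

Give $\tV$ the smooth structure of a homogeneous space of $H$. If $L$ acts smoothly, this is the original structure. The group $\Gamma$ normalizes $H$, so it acts smoothly, and the structure descends to $V$. We have
$$T_x\tV=\fh^s(x)/\fh^0(x)\ \oplus\ \R X\ \oplus\ \fh^u(x)/\fh^0(x).$$
This splitting is $H$-invariant, hence smooth, and it is hyperbolic by Proposition \ref{hyp}. The functionals $\mu_x$ define a smooth $1$-form $\lambda$, invariant under $H$ and $\Gamma$, with $\lambda(X)=1$. It remains to show that $\lambda$ is a contact form.

\subsection{The Simple Case: The Contact Form}
Choose $x$ over a periodic orbit, so that $\gamma x=\varphi^Tx$ for some $\gamma\in\Gamma$ and $T>0$. Then
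\begin{equation}\label{periodic}
\|\xi\|_{x_{nT}}=\|\rho(\gamma)^{-n}\xi\|_x.
\end{equation}

\begin{lemma}\label{rankone}
The algebra $\fs$ has real rank one.
\end{lemma}

\begin{proof}
By the Jordan decomposition, $\rho(\gamma)^{-1}=u\,e^{\ad Y}$ on $\fs$. Here the factors commute, $Y$ lies in a Cartan subspace $\fa$, and the norms of $u^{\pm n}$ grow at most polynomially. Let $f\in\cF$ contain $\fa$, and let $v\in\fs/f$ be an eigenvector of $\ad Y$ with eigenvalue $\nu$. By \eqref{periodic}, $\|v\|_{x_{nT}}$ equals $e^{n\nu}$ up to polynomial factors.

By (D), these eigenvalues are all positive or all negative. So $f$ contains the sum of the nonpositive eigenspaces of $\ad Y$, or the sum of the nonnegative ones. Each sum is parabolic, and is therefore contained in at most one member of $\cF$.

Thus at most two members of $\cF$ contain $\fa$. These members are in bijection with the Weyl group orbit of a nonzero vector of $\fa$. Since $\fs$ is simple, that orbit spans $\fa$ and has sum zero. Hence $\dim\fa=1$.
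\end{proof}

\begin{lemma}\label{iscontact}
The form $\lambda$ is a contact form.
\end{lemma}

\begin{proof}
The proper parabolics $\fp(x)$ and $\fq(x)$ span $\fs$, so they are opposite. Write $\fp(x)=\fz\oplus\fu^+$ and $\fq(x)=\fz\oplus\fu^-$. Here $\fz=\mathfrak m\oplus\fa$ is the common Levi factor, decomposed using a Cartan involution $\vartheta$ which preserves it. Let $Z\in\fs$ be dual to $\mu_x|_\fs$ under the Killing form $\langle\cdot,\cdot\rangle$.

The functional $\mu_x$ vanishes on $[\fp(x),\fp(x)]\subseteq\fh^s(x)$ and on $[\fq(x),\fq(x)]\subseteq\fh^u(x)$. So $Z$ lies in the center of $\fz$. Up to sign, $d\lambda_x$ is the form
$$(\xi,\eta)\mapsto\mu_x([\xi,\eta])=\langle[Z,\xi],\eta\rangle$$
on $T_x\tV/\R X\cong\fu^+\oplus\fu^-$.

Suppose that this form is degenerate. Then $\ad Z$ kills a nonzero vector $e$ in a restricted root space. The real parts of its eigenvalues on that space are given by the $\fa$-component of $Z$, so $Z\in\mathfrak m$. Hence $Z$ also commutes with $\vartheta e$. For a suitable $s\in\R$, the element $w=\exp s(e+\vartheta e)$ represents the Weyl reflection. It exchanges $\fp(x)$ and $\fq(x)$, and it fixes $Z$. Since $\fh^0(x)=(\fz\oplus\R X)\cap\ker\mu_x$, the point $x'=wx$ satisfies
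$$\fp(x')=\fq(x),\qquad\fh^0(x')=\fh^0(x).$$

The automorphism $\rho(\gamma)$ preserves $\fp(x)$ and $\fq(x)$. It therefore lies in the product of $\exp(\ad\fa)$ with a compact group with Lie algebra $\mathfrak m$. Replacing $\gamma$ by a power and $T$ by a multiple, we have $\rho(\gamma)=e^{\ad Y}$ with $Y\in\fz$. Adding a multiple of $X$, we may take $Y\in\fh^0(x)$.

Now $\varphi^{-T}\gamma\exp(-Y)$ fixes $x$ and commutes with the transitive group $H$, so it is the identity. As $Y\in\fh^0(x')$, we get $\gamma x'=\varphi^Tx'$. By Proposition \ref{hyp} and \eqref{periodic} at $x'$, the map $\rho(\gamma)^{-1}$ expands $\fs/\fp(x')$. By the same statements at $x$, it contracts $\fs/\fq(x)$. These are the same nonzero space, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Suppose that $\fl/\R X$ has a nonzero radical. Let $\fh$ be the preimage of the last nonzero term of the derived series of the radical. Corollary \ref{caseb} gives (b).

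Otherwise $\fl=[\fl,\fl]\oplus\R X$ with $[\fl,\fl]$ semisimple. A simple ideal $\fs$ is invariant under a finite index subgroup of $\Gamma$, and we take $\fh=\fs\oplus\R X$. By Proposition \ref{transitive} and Lemma \ref{iscontact}, a finite cover of the flow is a contact Anosov flow with smooth splitting, for the homogeneous smooth structure. By Theorem \ref{BFL}, the flow is of rank one type. The conjugacy is smooth for the homogeneous structure, and hence for the original one when $L$ acts smoothly.

By Lemma \ref{rankone}, $\fs$ has rank one. A one-parameter subgroup of $L$ commuting with $S$ leaves the maps $\fp$ and $\fq$ invariant. These maps separate nearby weak plaques, by the proof of Proposition \ref{transitive}. So the subgroup preserves all weak leaves, and it is contained in the flow, as in Lemma \ref{stab}(b). Hence $\fl=\fs\oplus\R X$.
\end{proof}

\section{Proof of Theorem \ref{main} and the Corollaries}\label{sec:end}

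\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{lie}, $\cG$ is a Lie group. If $\dim\cG=1$, its identity component is the flow, and $\cG_c$ is discrete. Otherwise apply Theorem \ref{class} to $L=\cG$. Its case (b) contradicts nondegeneracy, so the flow is of rank one type.

Conversely, consider the flow of $X_0/(1+\alpha(X_0))$. Let $\psi^t$ be the flow of $X_0$ and $\lambda_0$ its contact form. On the universal cover $\alpha=dF$, and $x\mapsto\psi^{F(x)}x$ conjugates the first flow to $\psi^t$. This map preserves the weak leaves and pulls $\lambda_0$ back to the invariant form $\lambda_0+\alpha$. So it matches the strong foliations. The isometry group of the symmetric space then shows that $\cG_c$ is not discrete.

For the last assertion, let $H$ be generated by the flow and the $\Gamma$-conjugates of the given one-parameter group. It is a connected Lie subgroup of $\cG$ consisting of $C^\infty$ diffeomorphisms. A continuous action of a Lie group by $C^\infty$ diffeomorphisms is $C^\infty$ \cite[Chapter V]{mz}. Apply Theorem \ref{class} to $L=\Gamma H$, topologized so that $H$ is open.
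\end{proof}

\begin{proof}[Proof of Corollary \ref{contact}]
A contact Anosov flow preserves a volume, so it is transitive. Nondegeneracy follows from a standard computation, compare \cite{gog}. Let $\lambda$ be the contact form, and suppose that $x,K,B$ are as in Definition \ref{nondeg}. Choose $a_n\in K$ at distance $r_n\to0$ from $x$, with $r_n>0$ and with limiting unit direction $v\in E^u$. Choose a unit vector $w\in E^s$ with $d\lambda(v,w)\neq0$, and $b_n\in B$ at distance $r_n$ in the direction $w$.

As $\Delta_x(a_n,b_n)=0$, the points $x,a_n,[a_n,b_n],b_n$ are the vertices of a closed quadrilateral whose sides lie in strong leaves. The integral of $\lambda$ around it is zero. After rescaling by $r_n^{-1}$, the quadrilaterals converge with bounded length to the parallelogram spanned by $v$ and $w$. By Stokes' theorem, the integral is $r_n^2(d\lambda(v,w)+o(1))$, a contradiction.
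\end{proof}

The next proof uses Journ\'e's theorem \cite{journe}: a function which is uniformly $C^\infty$ along two transverse foliations with uniformly $C^\infty$ leaves is $C^\infty$. The argument is close in spirit to the dichotomy of Tsujii and Zhang \cite{tz}.

\begin{proof}[Proof of Corollary \ref{three}]
By Theorem \ref{main}, it suffices to treat a degenerate flow. In dimension three the continuum $K$ is an arc. So the open invariant set $\Omega\subseteq V$ on which $W^s$ and $W^u$ are locally jointly integrable is nonempty, hence dense. Each local integral surface is a graph over a smooth transversal to $X$, and it is smooth by Journ\'e's theorem. Let $\lambda$ be the continuous invariant $1$-form with kernel $E^s\oplus E^u$ and $\lambda(X)=1$. Then $\lambda$ is smooth and closed on $\Omega$.

Take a periodic point $x\in\Omega$ and $R\geq1$. The compact set $W_R=\bigcup_t\overline{W^s_R(\varphi^tx)}$ is forward invariant and lies in $\Omega$. Let $M_j$ be the supremum on $W_R$ of the $j$-th derivative of $\lambda$ along strong stable leaves. Differentiating $\lambda=(\varphi^1)^*\lambda$ gives
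$$M_k\leq\|D\varphi^1\|\,\|D\varphi^1|_{E^s}\|^kM_k+C_k\sum_{j<k}M_j,$$
with $C_k$ independent of $R$. For large $k$, the coefficient of $M_k$ on the right is less than $\frac12$. Interpolation on unit arcs gives $M_j\leq\delta M_k+C_{k,\delta}M_0$ for $j<k$ and any $\delta>0$. So all $M_k$ are bounded independently of $R$.

As $W^{cs}(x)$ is dense, $\lambda$ is uniformly smooth along all strong stable leaves. By invariance it is so along $W^{cs}$, and by symmetry along $W^u$. Journ\'e's theorem shows that $\lambda$ is smooth on $V$, and then $d\lambda=0$ by density.

Thus $E^s\oplus E^u$ is integrable. A transitive codimension one Anosov flow with this property is a constant roof suspension \cite[Theorem 3.7]{plante}. The return map is an Anosov diffeomorphism of a surface, so it is conjugate to an automorphism of $\mathbb T^2$ \cite{franks}. Hence $\tV=\R^3$, with $W^s$, $W^u$ and the flow as the coordinate directions, and $\cG=\Homeo(\R)^2\times\R$. This group is not a Lie group, whereas flows of rank one type are nondegenerate. So the three cases are exclusive.
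\end{proof}

\begin{proof}[Proof of Corollary \ref{hidden}]
Scale the metric so that the curvature is at most $-1$. We have $\tV=S\widetilde M$. An element of $\cG$ acts on the two weak leaf spaces, each of which is $\partial\widetilde M$. The two actions agree, since their product preserves the set of pairs of distinct points. The resulting map is M\"obius, because the logarithm of the cross ratio is a fixed multiple of the time shift around a quadrilateral of strong leaves \cite{otal}. Only flow maps act trivially on the boundary.

Conversely, each M\"obius map induces an element of $\cG$ commuting with the flip, continuously and compatibly with composition \cite{biswas}. So $\cG=\Mob(\partial\widetilde M)\times\R$. The group $\Mob(\partial\widetilde M)$ acts properly on triples of distinct points, and $\Gamma$ acts cocompactly on them. Hence, if $\cG_c$ is discrete, it contains $\Gamma$ with finite index.

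Otherwise the flow is of rank one type, by Corollary \ref{contact}. The conjugacy identifies the fundamental groups of a finite cover $M'$ of $M$ and of a locally symmetric manifold $M_0$. Their marked length spectra satisfy $\ell_{M'}(\gamma)=\ell_{M_0}(\gamma)+\int_\gamma\alpha$. Comparing $\gamma$ with $\gamma^{-1}$ gives $\ell_{M'}=\ell_{M_0}$. A closed negatively curved manifold with the marked length spectrum of a locally symmetric one is isometric to it \cite{ham,bcg}. So $M$ is locally symmetric.

Finally, let $\Lambda\subseteq\Mob(\partial\widetilde M)$ be generated by $\Gamma$ and the lifts of all hidden symmetries. It commensurates $\Gamma$. Suppose that $[\Lambda:\Gamma]<\infty$, and let $\Gamma_0$ be the normal core of $\Gamma$ in $\Lambda$. An element of $\Lambda$ which normalizes a subgroup $\Gamma'\subseteq\Gamma$ also normalizes $\Gamma'\Gamma_0$. So hidden symmetries occur only on the finitely many covers with $\Gamma'\supseteq\Gamma_0$, and there are finitely many on each.

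Infinitely many hidden symmetries therefore force $[\Lambda:\Gamma]=\infty$. By the first assertion, $M$ is locally symmetric. By Mostow rigidity, $\Lambda$ consists of isometries. A lattice of infinite index in its commensurator is arithmetic, by Margulis' criterion \cite{margulis}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arens} R. Arens, \emph{Topologies for homeomorphism groups}, Amer. J. Math. 68 (1946).

\bibitem{bfs} U. Bader, A. Furman and R. Sauer, \emph{Lattice envelopes}, Duke Math. J. 169 (2020).

\bibitem{bfl} Y. Benoist, P. Foulon and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992).

\bibitem{bcg} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem{biswas} K. Biswas, \emph{On Moebius and conformal maps between boundaries of CAT$(-1)$ spaces}, Ann. Inst. Fourier 65 (2015).

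\bibitem{bow} B. Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. 269 (2014).

\bibitem{eb} P. Eberlein, \emph{Isometry groups of simply connected manifolds of nonpositive curvature II}, Acta Math. 149 (1982).

\bibitem{fwhid} B. Farb and S. Weinberger, \emph{Hidden symmetries and arithmetic manifolds}, Contemp. Math. 387 (2005).

\bibitem{fw} B. Farb and S. Weinberger, \emph{Isometries, rigidity and universal covers}, Ann. of Math. 168 (2008).

\bibitem{franks} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14 (1970).

\bibitem{ghys} \'E. Ghys, \emph{Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem{gog} A. Gogolev, \emph{Rigidity from the strong unstable foliation for higher-dimensional Anosov and partially hyperbolic flows}, arXiv:2609.38787.

\bibitem{grh} A. Gogolev and F. Rodriguez Hertz, \emph{Smooth rigidity for higher dimensional contact Anosov flows}, arXiv:2206.06449.

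\bibitem{ham} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. 9 (1999).

\bibitem{journe} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem{margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{mit} D. Mitsutani, \emph{Symmetries of geodesic flows on covers and rigidity}, arXiv:2402.09576.

\bibitem{mj} M. Mj, \emph{Pattern rigidity and the Hilbert--Smith conjecture}, Geom. Topol. 16 (2012).

\bibitem{mz} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{newman} M. H. A. Newman, \emph{A theorem on periodic transformations of spaces}, Quart. J. Math. 2 (1931).

\bibitem{hs} OpenAI, \emph{The Hilbert--Smith conjecture in every finite dimension}, preprint, September 2026, \url{https://github.com/openai/math}.

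\bibitem{otal} J.-P. Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana 8 (1992).

\bibitem{pardon} J. Pardon, \emph{The Hilbert--Smith conjecture for three-manifolds}, J. Amer. Math. Soc. 26 (2013).

\bibitem{plante} J. F. Plante, \emph{Anosov flows}, Amer. J. Math. 94 (1972).

\bibitem{tz} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).

\end{thebibliography}

\end{document}
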